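\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Rf}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (\textit{#2})\textbf{.}\ }

\title{Long--time Behavior of the Surface Diffusion Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic shapes of embedded surface diffusion flows in $\R^n$, $n\geqslant3$, with no smallness, symmetry or curvature assumption. Along any global flow, every limit of the enclosed sets is an at most countable union of balls, possibly with spherical cavities. The total time that a flow spends away from such shapes is bounded in terms of its initial area alone. The proof rests on a version of Alexandrov's theorem in which only $\int|\nabla H|$ is assumed to be small. We then show that the radii can be different even for a connected hypersurface: for $n\geqslant5$ there are embedded spheres whose flow exists for all time and converges to three tangent balls which do not all have the same radius. Hence the limit of a global flow need not be a critical point of the volume--constrained Area functional.
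\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth family of closed hypersurfaces $\pa E_t\subseteq\R^n$ moves by \emph{surface diffusion} if its outer normal velocity is
\begin{equation}\label{sdf}
V=\Delta H,
\end{equation}
where $H$ is the mean curvature and $\Delta$ the Laplacian of the induced metric. This law goes back to Mullins~\cite{Mu} and models the transport of atoms along the surface of a heated solid. The volume of $E_t$ is constant, while the area satisfies
\begin{equation}\label{diss}
\frac{d}{dt}\A(\pa E_t)=-\int_{\pa E_t}|\nabla H|^2\,d\mu .
\end{equation}
The equation is of fourth order and has no maximum principle. In particular, embeddedness can be lost~\cite{GI,MaSi}. The local theory is due to Escher, Mayer and Simonett~\cite{EMS}.

\begin{thm}\label{ems}
Every smooth closed immersed hypersurface is the initial datum of a unique maximal smooth solution of~\eqref{sdf}. The solution depends continuously on the datum, and the existence time is bounded from below on compact subsets of $C^{2,\alpha}$.
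\end{thm}

The behavior for large times is well understood near a stable equilibrium. Circles and spheres were treated in~\cite{EG,EMS,W1}, and strictly stable critical sets of the flat three--torus by Acerbi, Fusco, Julin and Morini~\cite{AFJM}. The latter result was extended to all dimensions by Diana, Fusco and Mantegazza~\cite{DFM}, whose paper is our starting point, and by De Gennaro, Diana, Kubin and Kubin~\cite{DDKK}. Far from equilibrium, Wheeler has recently constructed surfaces that pinch off in finite time~\cite{W3}. He had previously proved that every global flow of closed \emph{curves} converges to a possibly multiply covered circle~\cite{W2}. For $n\geqslant3$ we know of no result describing a general global solution.

Such results exist for other volume preserving flows. Julin and Niinikoski~\cite{JN} proved that in $\R^2$ and $\R^3$ the volume preserving mean curvature flow approaches, up to translations, a union of \emph{equal} balls. See~\cite{JMPS,JMOS} for rates and for the Mullins--Sekerka flow. These works rely on versions of Alexandrov's theorem which, like those of~\cite{CM,DM}, require $H$ to be equal or close to a single constant. Formula~\eqref{diss} gives nothing of the kind. The Poincar\'e inequality on $\pa E_t$ degenerates when thin necks form, so a small dissipation bounds neither the oscillation of $H$ nor any of its $L^p$ norms with $p\geqslant1$.

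Our aim is to find the asymptotic shapes in spite of this. We prove three results.
\begin{itemize}
\item If smooth sets have bounded area and $\int|\nabla H|\,d\mu\to0$, then each of their limits is a countable union of balls with spherical cavities (Theorem~\ref{alex}).
\item In every dimension $n\geqslant3$, every global embedded flow approaches the family of such sets as $t\to+\infty$. For any embedded flow, global or not, the time spent away from this family is bounded in terms of the initial area (Theorem~\ref{main}).
\item For $n\geqslant5$ there are global embedded flows of topological spheres that converge to three tangent balls, the middle one being strictly smaller than the other two (Theorem~\ref{example}).
\end{itemize}
The last result shows that the analogues of the conclusions of~\cite{W2} and~\cite{JN} are false. Mass keeps moving from the small ball to the large ones, but this very motion closes the necks, and the transfer stalls before equilibrium is reached. Two questions are left open. We do not prove that a general global flow has only one limit, and our example does not cover $n=3,4$.

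For the first theorem we cut the hypersurface along level sets of $H$ and test the first variation of each piece with an infinitesimal continuous Steiner symmetrization. The use of this deformation to prove symmetry is due to Brock~\cite{Br}, see also~\cite{CHVY}. Here it has to be carried out on hypersurfaces with boundary, which enclose no set. For the example we differentiate the dissipation, as in~\cite{AFJM,DFM}, after removing from it the flux through the necks. The remaining unstable mode is eliminated by Wa\.zewski's shooting argument~\cite{Wa}. Shooting was used by Chen and Sun~\cite{CS} to produce a neck that closes in infinite time under the mean curvature flow.

\section{Preliminaries}

Throughout, $m=n-1\geqslant2$. A \emph{smooth set} is a bounded open set with smooth boundary, not necessarily connected. We denote by $\nu$ the outer unit normal, by $B$ the second fundamental form, by $H$ its trace (equal to $m$ on the unit sphere) and by $\mu$ the area measure. An \emph{embedded flow} is a smooth family of smooth sets whose boundaries satisfy~\eqref{sdf}. Along a flow,
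\begin{equation}\label{evol}
\pa_t\mu=HV\mu,\qquad \pa_tH=-LV,\qquad\text{where } L=\Delta+|B|^2 .
\end{equation}
The bilinear form of $-L$ is $\Pi(w,w')=\int(\nabla w\cdot\nabla w'-|B|^2ww')\,d\mu$, and $\Pi(w)=\Pi(w,w)$.

On a closed hypersurface the Michael--Simon inequality~\cite{MS} reads
\begin{equation}\label{ms}
\Big(\int f^{\frac m{m-1}}d\mu\Big)^{\frac{m-1}m}\leqslant C_n\int\big(|\nabla f|+|H|f\big)\,d\mu,\qquad f\geqslant0 .
\end{equation}
The \emph{oriented varifold} of an oriented hypersurface is the image of $\mu$ under $p\mapsto(p,\nu(p))$. We use the following theorems of Allard~\cite{Al} and Menne~\cite{Me}.

\begin{thm}\label{gmt}
Let $S_j$ be compact smooth hypersurfaces with boundary, contained in a fixed ball, with $\A(S_j)+\int_{S_j}|H|\,d\mu+\Ha^{m-1}(\pa S_j)$ bounded. Then a subsequence converges to an integral varifold of bounded first variation. Such a varifold is carried by countably many $C^2$ hypersurfaces, and its generalized mean curvature agrees almost everywhere with their mean curvature.
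\end{thm}

\begin{defn}
A family of distinct open balls is \emph{laminar} if any two of them are disjoint or nested. A set $E$ is a \emph{ball configuration} if
\[
\chi_E=\sum_i\sigma_i\chi_{B_i}\quad\text{a.e.},\qquad \sigma_i\in\{-1,1\},\qquad\sum_i\A(\pa B_i)<+\infty,
\]
for an at most countable laminar family $\{B_i\}$. The balls with $\sigma_i=-1$ are the cavities.
\end{defn}

Distinct spheres meet in $\Ha^m$--null sets, so the perimeter of $E$ is $\sum_i\A(\pa B_i)$.

\section{An Alexandrov theorem for the dissipation}

Let $S$ be a compact, embedded, oriented hypersurface with boundary, contained in the ball $\{|X|<M/2\}$. Fix a unit vector $e$, write points as $z+xe$ with $z\in e^\perp$, and let $\Rf_e$ be the reflection in $e^\perp$.

An intersection of $S$ with a line $z+\R e$ is \emph{exceptional} if it is tangential or lies on $\pa S$. We say that $S$ is in \emph{general position} if it is semialgebraic and, for $z$ outside a closed semialgebraic set of dimension at most $m-2$, the line has at most one exceptional point, which is either an interior fold of the projection or a transversal intersection on $\pa S$. By the multijet transversality theorem~\cite{GG} and polynomial approximation, this can be achieved by an arbitrarily $C^2$--small perturbation.

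On a line without exceptional points, call a point of $S$ an \emph{entry} if $\nu\cdot e<0$ and an \emph{exit} if $\nu\cdot e>0$. For $|x|\leqslant M$, let $w(z+xe)$ be the number of entries minus the number of exits below $x$. A \emph{chord of level} $k\in\mathbb Z$ is a component of $\{w\geqslant k\}$ in this segment. Each entry is the lower end of exactly one chord, and each exit is the upper end of exactly one chord. A chord is \emph{full} if both its ends are on $S$, and a \emph{half chord} if exactly one is. We define a measure $\gamma_S$ and a number $\mathfrak h(S)$ by
\[
\int f\,d\gamma_S=\int_{e^\perp}\sum_{[p,q]\text{ full}}f(p,\nu_p,q,\nu_q)\,dz,\qquad
\mathfrak h(S)=\int_{e^\perp}\#\{\text{half chords}\}\,dz .
\]

\begin{lem}\label{steiner}
If $S$ is in general position and $\lambda\geqslant0$, then
\[
\frac12\int|\nu_q-\Rf_e\nu_p|^2\,d\gamma_S+\frac{\lambda M}4\,\mathfrak h(S)\leqslant M\int_S|H-\lambda|\,d\mu+3M\,\Ha^{m-1}(\pa S).
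\]
\end{lem}

\begin{proof}
Near a line without exceptional points, $S$ is a union of graphs $x_i(z)$, whose number is bounded independently of $z$. Let $s_i$ be the sign of $\nu\cdot e$ on the $i$--th graph and $n_i=\nabla x_i/\sqrt{1+|\nabla x_i|^2}$, so that $s_iH_i=-\Div n_i$. Let $u_i\in[-M,M]$ be the height of the midpoint of the chord ending at $x_i$. The field $Y=\sum_iu_in_i$ on $e^\perp$ is bounded, compactly supported and piecewise smooth. Sets of dimension $m-2$ are removable for its divergence, hence
\begin{equation}\label{ibp}
\int\sum_is_iu_iH_i\,dz=\int\sum_i\nabla u_i\cdot n_i\,dz+\int_{\mathcal J}[Y]\cdot\eta\,d\Ha^{m-1}.
\end{equation}
Here $\mathcal J$ is the projection of the folds and of $\pa S$, $\eta$ is its unit normal pointing to the side with more graphs, and $[Y]$ is the value on that side minus the value on the other.

\emph{Folds.} Two graphs are created at some height $x$. The vector $n_i$ tends to $\eta$ on the upper one and to $-\eta$ on the lower one. If the lower one is an entry, they bound a new chord, nothing else changes, and $[Y]=0$. Otherwise they split a chord $[l,r]$ into $[l,x]$ and $[x,r]$. The two new graphs then contribute $(r-l)/2$ to $[Y]\cdot\eta$. The values of $u$ at $l$ and $r$ change by $(r-x)/2$ and $(x-l)/2$ in modulus, and $|n_i|\leqslant1$. Hence $[Y]\cdot\eta\geqslant0$.

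\emph{Boundary.} One graph is created at height $x$, and $w$ changes by one above $x$. Only the chords containing $x$ are affected. They form a nested family $[l_k,r_k]$, and each of their ends exchanges its partner for the next one in the family, or for $x$. The sequences $l_k$ and $r_k$ are monotone, so the changes of $u$ telescope: they sum to at most $M$ over the lower ends and to at most $M$ over the upper ends. Counting the new graph, $|[Y]|\leqslant3M$.

\emph{Regular part.} A half chord contributes $\frac12\nabla x_i\cdot n_i\geqslant0$ to $\sum\nabla u_i\cdot n_i$. For a full chord $[p,q]$ set $W_p=\sqrt{1+|\nabla x_p|^2}$, and likewise $W_q$. Its contribution is
\[
\tfrac12(\nabla x_p+\nabla x_q)\cdot(n_p+n_q)=\tfrac12(W_p+W_q)(1-\nu_q\cdot\Rf_e\nu_p)\geqslant\tfrac12|\nu_q-\Rf_e\nu_p|^2 .
\]

Finally, write $H_i=\lambda+(H_i-\lambda)$ on the left of~\eqref{ibp}. In $\sum s_iu_i$ the two ends of a full chord cancel, while each half chord contributes at most $-M/4$.
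\end{proof}

\begin{prop}\label{piece}
Let $S_j\subseteq\{|X|<M/2\}$ be compact, embedded, oriented hypersurfaces with boundary and with bounded area. Assume that, for some $\lambda\geqslant0$,
\[
\int_{S_j}|H-\lambda|\,d\mu+\Ha^{m-1}(\pa S_j)\to0 .
\]
Then, along a subsequence, their oriented varifolds converge to a finite sum of outward oriented spheres $\pa B_i$ with positive integer multiplicities $\theta_i$. The balls $B_i$ are pairwise disjoint and have radius $m/\lambda$. If $\lambda=0$, the limit is zero.
\end{prop}

\begin{proof}
Let $\mathcal V$ be the limit of a subsequence. For every $C^1$ field $Y$,
\begin{equation}\label{fv}
\int\Div_{\nu^\perp}Y\,d\mathcal V=\lambda\int Y\cdot\nu\,d\mathcal V .
\end{equation}
If $\lambda=0$, the choice $Y=X$ gives $\mathcal V=0$, so let $\lambda>0$. By Theorem~\ref{gmt} there are countably many oriented $C^2$ hypersurfaces $(M_\alpha,\nu_\alpha)$ and Borel sets $K_\alpha\subseteq M_\alpha$ such that $\mathcal V$ has the same null sets as the sum of the oriented varifolds of the $K_\alpha$. Moreover $K=\bigcup K_\alpha$ has finite $\Ha^m$--measure.

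\step1{Pairing}
Fix $e$ and perturb the $S_j$ into general position, without changing the hypotheses or the limit. By Lemma~\ref{steiner}, $\mathfrak h(S_j)\to0$, and a subsequence of $\gamma_{S_j}$ converges to a measure $\gamma$ carried by
\[
\{q=p+\ell e,\ \ \ell\geqslant0,\ \ \nu_q=\Rf_e\nu_p\}.
\]
Since $dz=|\nu\cdot e|\,d\mu$, the marginals of $\gamma$ are $(\nu\cdot e)^-\mathcal V$ and $(\nu\cdot e)^+\mathcal V$. Where $\ell=0$, rectifiability gives $\nu_q=\pm\nu_p$, which forces $\nu_p=-e$. So $\ell>0$ holds $\gamma$--a.e., for all but countably many $e$.

\step2{The limit is a union of spheres}
Call $q\in K_\beta$ a \emph{partner} of $p\in K_\alpha$ if
\[
\kappa(p,q):=-\frac{2(q-p)\cdot\nu_\alpha(p)}{|q-p|^2}>0\qquad\text{and}\qquad\nu_\beta(q)-\nu_\alpha(p)=\kappa(p,q)(q-p).
\]
The last identity says that the two normals are exchanged by the reflection that swaps $p$ and $q$. By Step~1 and Fubini's theorem, almost every $p\in K_\alpha$ has a partner in almost every direction $e$ with $e\cdot\nu_\alpha(p)<0$.

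For fixed $q$, both sides of the identity are $C^1$ in $p\in M_\alpha$. Their differentials therefore agree almost everywhere on the set where it holds:
\[
d\nu_\alpha(\tau)=\kappa\,\tau-(\pa_\tau\kappa)(q-p),\qquad\tau\in T_pM_\alpha .
\]
The normal component gives $\pa_\tau\kappa=0$. Hence $\kappa(p,q)=H_\alpha(p)/m$ for almost every pair of partners, where $H_\alpha$ is the mean curvature of $M_\alpha$. A null set of points $q$ is seen from $p$ in a null set of directions. So, for almost every $p$ and $e$, all the partners of $p$ in direction $e$ lie on the sphere of radius $m/H_\alpha(p)$ which passes through $p$ with outer normal $\nu_\alpha(p)$. In particular, almost all of this sphere belongs to $K$.

Since $\Ha^m(K)<+\infty$, only countably many spheres $\pa B_i$ arise in this way. Thus $\mathcal V$ is the sum of the outward oriented $\pa B_i$ with integer valued densities $\theta_i(p)$. For almost every $e$, the measure $\gamma$ pairs each point of $\pa B_i$ with the other intersection of its line with $\pa B_i$. Comparing the marginals, $\theta_i$ is invariant under almost every reflection of $B_i$, hence it is constant. By~\eqref{fv} and Theorem~\ref{gmt} all the radii equal $m/\lambda$, so the family is finite.

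\step3{The balls are disjoint}
Suppose that $B_1\neq B_2$ overlap. Choose $e$ as in Step~2, close to the direction joining the centers. Then an open set of lines meets $B_1\cup B_2$ in an interval longer than $2m/\lambda$.

The functions $w_j$ associated with $S_j$ jump only across $S_j$ and across the shadow of $\pa S_j$, whose area is at most $2M\Ha^{m-1}(\pa S_j)$. So they are bounded in $BV$ and converge in $L^1$ to $\sum\theta_i\chi_{B_i}$. The chords of level one fill $\{w_j\geqslant1\}$, and the full ones define a measure smaller than $\gamma_{S_j}$. In the limit we obtain
\[
\chi_{\bigcup B_i}(z+xe)=\sum_i\alpha_i(z)\chi_{B_i}(z+xe)
\]
for some functions $\alpha_i\geqslant0$. On almost every line the intersections with the various spheres are all distinct. A component of $\bigcup B_i$ on such a line starts where the line enters some $B_i$, and this forces $\alpha_i=1$. The right hand side then drops by one where the line leaves $B_i$, so the component ends there. Its length is at most $2m/\lambda$, a contradiction.
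\end{proof}

\begin{thm}\label{alex}
Let $E_j\subseteq\R^n$, $n\geqslant3$, be smooth sets with
\[
\A(\pa E_j)\leqslant A\qquad\text{and}\qquad\int_{\pa E_j}|\nabla H|\,d\mu\to0 .
\]
If $E_j\to E$ in $L^1_{\rm loc}$, then $E$ is a ball configuration.
\end{thm}

\begin{proof}
\step1{The mean curvature is quantized}
Along a subsequence, the images of the area measures under $p\mapsto(p,H(p))$ converge vaguely to a finite measure $\mathfrak m$ on $\R^n\times\R$, whose variables we call $(X,h)$. Apply~\eqref{ms} to $f(p,H(p))$, with $0\leqslant f\in C^1_c$. The term containing $\nabla H$ disappears in the limit, so
\[
\Big(\int f^{\frac m{m-1}}d\mathfrak m\Big)^{\frac{m-1}m}\leqslant C\int\big(|\nabla_Xf|+|h|f\big)\,d\mathfrak m .
\]
By approximation we may take $f=\zeta(X)\chi_I(h)$, with $\zeta\geqslant0$ bounded and Lipschitz and $I$ a bounded interval.

With $\zeta=1$, we see that for $I\subseteq[-\Lambda,\Lambda]$ the mass $\mathfrak m(\R^n\times I)$ is either zero or at least $c\Lambda^{-m}$. Hence $\mathfrak m$ is carried by $\R^n\times\{\lambda_k\}_k$, for a locally finite set of values $\lambda_k$. With radial $\zeta$, the function $u(\rho)=\mathfrak m(\{|X|>\rho\}\times\{\lambda_k\})$ satisfies $u^{(m-1)/m}\leqslant C(-u'+|\lambda_k|u)$ almost everywhere. For large $\rho$ the last term is absorbed, so $u$ vanishes at a finite radius. Thus each level of $\mathfrak m$ has compact support.

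Choose $f_k\in C^\infty_c(\R^n\times\R;[0,1])$ with disjoint supports, such that $f_k=1$ near the support of the $k$--th level and $f_k=0$ near the other levels. The tangential gradient of $f_k(p,H(p))$ tends to zero in $L^1(\pa E_j)$. By the coarea formula and Sard's theorem, there are regular values $t_{jk}\in(0,1)$ such that the disjoint pieces
\[
S_j^k=\{p\in\pa E_j:\ f_k(p,H(p))\geqslant t_{jk}\}
\]
satisfy the hypotheses of Proposition~\ref{piece} with $\lambda=|\lambda_k|$, after reversing the orientation if $\lambda_k<0$. Along a diagonal subsequence we obtain balls $B^k_i$ and multiplicities $\theta^k_i$, with $\sum_{k,i}\theta_i^k\A(\pa B_i^k)\leqslant A$.

\step2{High curvature carries no volume}
Let $\Lambda>0$ be different from all the $|\lambda_k|$. Let $g:\R\to[0,1]$ be smooth, equal to $1$ for $|h|\geqslant\Lambda$, and equal to $0$ for $|h|\leqslant\Lambda/2$ and near every $\lambda_k\in(-\Lambda,\Lambda)$ with $|\lambda_k|<\Lambda$. For $Y\in C^1_c(\R^n;\R^n)$ the divergence theorem on $\pa E_j$ gives
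\[
\Big|\int g(H)\,Y\cdot\nu\,d\mu\Big|=\Big|\int\Div_{\pa E_j}\!\Big(\frac{g(H)}H\,Y\Big)d\mu\Big|\leqslant\frac{CA}\Lambda\|\nabla Y\|_\infty+o(1).
\]
The rest of $\int Y\cdot\nu\,d\mu$ is, up to $o(1)$, the sum of the integrals over the $S^k_j$ with $|\lambda_k|<\Lambda$. Letting $j\to\infty$ and then $\Lambda\to\infty$, we find that
\[
\chi_E=\sum_{k,i}\operatorname{sgn}(\lambda_k)\,\theta^k_i\,\chi_{B_i^k},
\]
because both sides are integrable and have the same gradient. Collect equal balls and discard those with zero coefficient. Each remaining coefficient is the jump of $\chi_E$ at almost every point of the corresponding sphere, so it equals $\pm1$.

\step3{The family is laminar}
Balls coming from the same piece are disjoint. Suppose that two spheres, coming from different pieces $S_j$ and $S_j'$, cross each other. Consider an open family of parallel two--planes in which they cut two crossing circles, and which avoid the finitely many points where two spheres of the same piece touch.

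The currents associated with $S_j$ and $S'_j$ converge in the flat norm. By slicing~\cite[Section~4.3]{Fe} and the coarea inequality, we find one such plane and a subsequence with the following properties. The plane is transversal to the pieces and misses their boundaries, so the slices are finite unions of closed curves. The slices converge as currents to the limit circles, with their multiplicities. Finally, the length of each slice outside any neighborhood of its limit circles tends to zero.

Take thin annuli around the two crossing circles. For large $j$, a curve of $S_j$ that comes near the first circle stays in the first annulus. Testing with the angle form, one of these curves winds around the annulus. The same holds for $S'_j$ and the second annulus. Two such curves must intersect, against $S_j\cap S'_j=\emptyset$.
\end{proof}

\section{Asymptotic behavior of embedded flows}

For $A>0$ we set
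\[
\mathfrak d_A(E)=\inf\Big\|\chi_E-\sum_i\sigma_i\chi_{B_i}\Big\|_{L^1(\R^n)},
\]
where the infimum is over all signs $\sigma_i=\pm1$ and all finite laminar families with $\sum\A(\pa B_i)\leqslant A$.

\begin{thm}\label{main}
Let $n\geqslant3$ and let $E_t\subseteq\R^n$, $t\in[0,T)$, be an embedded surface diffusion flow, with $T\leqslant+\infty$ and $A=\A(\pa E_0)$.
\begin{enumerate}
\item For every $\eps>0$, the set of times at which $\mathfrak d_A(E_t)>\eps A^{n/m}$ has measure at most $C(n,\eps)A^{4/m}$.
\item If $T=+\infty$, then $\mathfrak d_A(E_t)\to0$ as $t\to+\infty$. Moreover, for any $t_j\to+\infty$ and $z_j\in\R^n$, every $L^1_{\rm loc}$--limit of $E_{t_j}-z_j$ is a ball configuration.
\end{enumerate}
\end{thm}

\begin{proof}
By scaling we may assume $A=1$.

\step1{A uniform form of Theorem~\ref{alex}}
We claim that $\mathfrak d_1(F_j)\to0$ for any smooth sets with $\A(\pa F_j)\leqslant1$ and $\int|\nabla H|\,d\mu\to0$. It is enough to prove this along a subsequence.

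Tile $\R^n$ with unit cubes $Q$. The Sobolev inequality in each cube gives $\sum_Q|F_j\cap Q|^{m/n}\leqslant C$. So, for $\eta>0$, the cubes with $|F_j\cap Q|\leqslant\eta$ contain a volume at most $C\eta^{1/n}$, and there are at most $C/\eta$ other cubes. Along a subsequence, the latter form finitely many groups of bounded diameter, located at points $z_j^k$ whose mutual distances diverge, and $F_j-z_j^k\to F^k$ in $L^1_{\rm loc}$. Then
\[
\limsup_{j\to\infty}\Big\|\chi_{F_j}-\sum_k\chi_{F^k+z_j^k}\Big\|_{L^1}\leqslant C\eta^{1/n}.
\]
By Theorem~\ref{alex} each $F^k$ is a ball configuration, and by lower semicontinuity their perimeters sum to at most one. Keeping finitely many balls from each $F^k$ and letting $\eta\to0$, the claim follows.

\step2{Conclusion}
By Step~1, for every $\eps>0$ there is $\delta(n,\eps)>0$ such that $\mathfrak d_1(E_t)\leqslant\eps$ whenever $\int|\nabla H|\,d\mu\leqslant\delta$. By~\eqref{diss},
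\[
\int_0^T\Big(\int_{\pa E_t}|\nabla H|\,d\mu\Big)^2dt\leqslant1,
\]
which gives (1) with $C=\delta^{-2}$.

For a test function $\zeta$ we have $\frac d{dt}\int_{E_t}\zeta=-\int\nabla H\cdot\nabla\zeta\,d\mu$. Mollifying $\chi_{E_t}$ at scale $\rho$, we get
\[
|E_t\triangle E_{t'}|\leqslant C\rho+\frac C\rho\int_t^{t'}\!\!\int|\nabla H|\,d\mu\,dt''\qquad\text{for all }\rho>0 .
\]
Hence, given $t_j\to+\infty$, there are $t_j'\in[t_j,t_j+1]$ with $\int_{\pa E_{t'_j}}|\nabla H|\,d\mu\to0$ and $|E_{t_j}\triangle E_{t'_j}|\to0$. Now (2) follows from Step~1 and Theorem~\ref{alex}.
\end{proof}

\begin{rem}
Embeddedness cannot be dropped, since Wente's immersed tori~\cite{We} are stationary. Cavities and different radii cannot be excluded either, since any finite union of disjoint spheres is stationary. In the rest of the paper we show that different radii occur also when $\pa E_t$ is connected.
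\end{rem}

\section{Evolution of geometric quantities near a chain of spheres}

From now on $n\geqslant5$, that is, $m\geqslant4$. We consider hypersurfaces of revolution about the $x$--axis, with profile $(x(s),r(s))$ parametrized by arclength, $x_s=\cos\theta$ and $r_s=\sin\theta$. The principal curvatures are $\kappa_1=-\theta_s$ and $\kappa_2=\cos\theta/r$, the latter with multiplicity $m-1$. Consequently
\begin{equation}\label{first}
(r^{m-1}\cos\theta)_s=Hr^{m-1}r_s .
\end{equation}
All functions are rotationally symmetric. Integrals, the norm $\|\cdot\|$ of $L^2$ and the form $\Pi$ refer to the measure $d\sigma=r^{m-1}ds$ on the profile. We write $\Div u=r^{1-m}(r^{m-1}u)_s$. Along the flow, besides~\eqref{evol},
\begin{equation}\label{evol2}
\pa_t\,ds=\kappa_1V\,ds,\qquad r_t=V\cos\theta,\qquad\theta_t=V_s .
\end{equation}

The \emph{catenoid} is the profile with $H=0$, $s\in\R$, $r(0)=1$ and $x(0)=\theta(0)=0$. On it $r^{m-1}\cos\theta=1$, and $x\to\pm\tau$ as $s\to\pm\infty$, for some $\tau\in(0,+\infty)$. It has Morse index one~\cite{TZ}. We need the following form of this fact, adapted to~\eqref{sdf}.

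\begin{lem}\label{cat}
On the catenoid there are $\beta>0$ and a smooth even function $h\neq0$, decaying exponentially with all its derivatives, such that $-L\Delta h=\beta h$ and
\[
\Pi(w)+2\beta\Big(\int hw\,d\sigma\Big)^2>0
\]
for every $w\neq0$ with $w_s\in L^2$ and $w\to0$ at both ends.
\end{lem}

\begin{proof}
The solutions of $Lw=0$ are spanned by $r_s$ and $\zeta=r\cos\theta-x\sin\theta$. These tend to $\pm1$ and to $-\tau$ respectively as $s\to\pm\infty$, so no nonzero solution vanishes at both ends. Since $\zeta(0)=1$, we can truncate $\zeta$ at its first zeros. The result has $\Pi=0$ and is not a solution, hence $\Pi$ is negative on some even function of compact support. We can make its mean zero by subtracting a multiple of a bump at distance $R$ and of width $R$, at a cost $O(R^{-m-2})$. So $\Pi(\Div u)<0$ for some odd $u$ of compact support.

Minimize $\Pi(\Div u)$ among odd $u$ with $\|u\|=1$ and $\Div u\in H^1$. For $\varphi=\Div u$ we have $\|\varphi\|^2\leqslant\|u\|\|\varphi_s\|$, so minimizing sequences have $\varphi$ bounded in $H^1$. Since $|B|\to0$ at infinity, the negative infimum $-\beta$ is attained. The Euler--Lagrange equation is $(L\varphi)_s=-\beta u$. Thus $h=-L\varphi/\beta$ satisfies $h_s=u$ and $\Delta h=\varphi$. The vector $(h,h_s,\varphi,\varphi_s)$ grows at most polynomially and solves a linear system whose limit at infinity has characteristic equation $z^4=-\beta$. No root is imaginary, so the decay is exponential~\cite{Co}.

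We have $\Pi(\varphi,w)=\beta\int hw\,d\sigma$ and $\Pi(\varphi)=-\beta$. Write $w=\alpha\varphi+w^\perp$ with $\Pi(\varphi,w^\perp)=0$. Then $\alpha=-\int hw\,d\sigma$, and the quantity in the statement equals $\beta\alpha^2+\Pi(w^\perp)$. If $v(0)=0$, then
\[
\int_0^S(v_s^2-|B|^2v^2)\,d\sigma=\int_0^Sr_s^2\big((v/r_s)_s\big)^2d\sigma+\frac{r^{m-1}r_{ss}}{r_s}\,v^2\Big|_{s=S}\geqslant0,
\]
and likewise for $s<0$. So $\Pi$ is not negative definite on any two--dimensional space, whence $\Pi(w^\perp)\geqslant0$. In case of equality, $w^\perp$ minimizes $\Pi$ on the $\Pi$--orthogonal complement of $\varphi$. Then $Lw^\perp=0$, hence $w^\perp=0$.
\end{proof}

Being even, $h$ can be written as $\hat h(r)$, with $\hat h$ smooth on $[1,+\infty)$.

We now consider closed hypersurfaces which are also symmetric under $x\mapsto-x$. We describe the half $x\geqslant0$ by $s\in[0,\ell]$, with $x(0)=\theta(0)=0$, $r(\ell)=0$ and $\cos\theta>0$ on $[0,\ell)$. Such a hypersurface is an embedded sphere. We assume that $r$ decreases (weakly) on $[0,s_0]$, increases on $[s_0,s_*]$ and decreases on $[s_*,\ell]$, with
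\[
a:=r(s_0)<\tfrac18,\qquad R_1:=r(0)>\tfrac12,\qquad R_2:=r(s_*)>\tfrac12 .
\]
The first two arcs are the \emph{neck arcs}, the third is the \emph{cap}, and $x_0=x(s_0)$.

Fix a smooth nonincreasing function $\chi(r)$, equal to $1$ for $r\leqslant1/4$ and to $0$ for $r\geqslant1/2$. We regard it as a function on the neck arcs, extended by zero on the cap. Define
\[
D=\min_{J\in\R}\|H_s+J\chi r^{1-m}\|^2,\qquad u=H_s+J\chi r^{1-m},
\]
where $J$ denotes from now on the minimizer. Then
\begin{equation}\label{orth}
\int u\chi\,ds=0,\qquad J\int\chi^2r^{1-m}ds=\int H\,d\chi=:[H].
\end{equation}
The number $[H]$ is an average of $H$ on the central ball minus an average on the outer one. The number $J$ measures the flux through the neck, and $D$ is the rest of the dissipation.

\begin{defn}
For $0<\delta\leqslant\eps$, such a hypersurface is an \emph{$(\eps,\delta)$--chain} if
\[
|H-m|\leqslant\eps,\qquad a\leqslant\delta^2,\qquad\delta/2\leqslant[H]\leqslant2\delta,\qquad D\leqslant a^{m-1}.
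\]
\end{defn}

Below $\eps$ is small, and $o(1)$ denotes a quantity that tends to zero with $\eps$, uniformly over all chains. Unless otherwise stated, $c$, $C$ and the constants implicit in $\approx$ depend only on $n$.

Integrating~\eqref{first}, we get
\[
r^{m-1}\cos\theta=a^{m-1}+(1+O(\eps))(r^m-a^m)\ \text{ on the neck arcs},\qquad\cos\theta=(1+O(\eps))r\ \text{ on the cap}.
\]
So $R_i=1+O(\eps)$. Moreover $(r^{m-1}(1-\cos\theta))_s=r^{m-2}(m-1-Hr)r_s$. Integrating this from the critical points of $r$, we find $\sin^2\theta\approx(r-a)(R_i-r)/r$ on the neck arcs and $\sin^2\theta\approx R_2-r$ on the cap. We record the consequences.
\begin{itemize}
\item The only critical points of $r$ are $0,s_0,s_*$, and they are nondegenerate. So the assumed shape persists along a smooth family, as long as $|H-m|\leqslant\eps$ and $a\leqslant\delta^2$.
\item On the neck arcs, $r\approx a+|s-s_0|$ and $|B|\approx1+a^{m-1}r^{-m}\leqslant C/r$. On the cap, $r\approx\ell-s$ and $|B|\approx1$.
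\item As $\eps\to0$, the neck magnified by $1/a$ converges in $C^2_{\rm loc}$ to the catenoid. Away from the neck, the half hypersurface converges in $C^2$ to a unit hemisphere and a unit sphere tangent to it.
\end{itemize}
In particular, by~\eqref{orth},
\begin{equation}\label{J}
J\approx\delta a^{m-2},\qquad a^{m-1}=o(1)J,\qquad\|H_s\|^2\leqslant Ca^{m-2},\qquad\Xi:=J+D^{1/2}\leqslant Ca^{3/2}.
\end{equation}

Set $N(w)^2=\|w_s\|^2+\||B|w\|^2$. Integrating $w_s$ from the region $r\geqslant1/2$, we have
\begin{equation}\label{pt}
|w|\leqslant CN(w)\,r^{1-m/2}.
\end{equation}
We write $N=N(V)+J$, where $V=\Delta H$. The function $\widetilde V=\Div u=V+J\chi_sr^{1-m}$ satisfies $N(\widetilde V-V)\leqslant CJ$. By~\eqref{pt}, $|r^{m-1}u|\leqslant CNr^{m/2+1}$ on the cap, and on the neck arcs $r^{m-1}u$ differs from its value at $s_0$ by at most $CNr^{m/2+1}$. By~\eqref{orth}, this value is at most $CNa^{m-2}\int\chi r^{2-m/2}ds\leqslant CNa^{m/2}$ in modulus; here we use $m\geqslant4$. Therefore
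\begin{equation}\label{u}
|u|\leqslant CNr^{1-m/2},\qquad D\leqslant CN^2,\qquad-\int_0^{s_0}V\,d\sigma=\int_{s_0}^\ell V\,d\sigma=J+o(1)N .
\end{equation}

The size of the neck will be followed through the gap between the two balls. Let $I=\int_0^\pi\sin^{m-1}s\,ds$, $\varrho(v)=(nv/I)^{1/n}$, $\Psi=(r^m-a^m\chi)/m$ and
\[
v_1=\int_0^{s_0}\Psi\,dx,\quad v_2=\int_{s_0}^\ell\Psi\,dx,\quad v_3=\int_{s_0}^\ell x\Psi\,dx,\qquad G=\frac{v_3}{v_2}-\varrho(v_2)-\varrho(2v_1).
\]
For a round ball, $\varrho(\int r^m\,dx/m)$ is the radius.

\begin{lem}\label{gap}
On a chain, let $i=1$ for $s\leqslant s_0$ and $i=2$ for $s\geqslant s_0$. Then
\begin{equation}\label{osc}
|H-m/R_i|\leqslant C\big(Jr^{2-m}+D^{1/2}r^{1-m/2}\big),
\end{equation}
where on the cap $Jr^{2-m}$ can be replaced by $J$. Moreover,
\[
\varrho(2v_1)=R_1+o(1)a,\qquad\varrho(v_2)=R_2+o(1)a,\qquad G=(2\tau+o(1))a,
\]
and $\int_{s_0}^\ell(x-x_0)V\,d\sigma=o(1)N$.
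\end{lem}

\begin{proof}
Since $H_s=u-J\chi r^{1-m}$, estimate~\eqref{osc} holds with $H(0)$ and $H(s_*)$ in place of $m/R_1$ and $m/R_2$. Let $g_i=r^{m-1}\cos\theta-r^m/R_i$, so that $(g_i)_s=(H-m/R_i)r^{m-1}r_s$. This function vanishes where $r=R_i$ and at the pole, and is $O(a^{m-1})$ at $s_0$. Integrating over the first arc and over the cap, we get $H(0)=m/R_1+O(\Xi)$ and $H(s_*)=m/R_2+O(\Xi)$. This proves~\eqref{osc}.

It follows that $|g_i|\leqslant C\Xi(R_i-r)$ for $r\geqslant1/2$, that $|g_2|\leqslant C\Xi r^{m/2+1}$ on the cap, and that $|g_i|\leqslant C(a^{m-1}+Jr^2+D^{1/2}r^{m/2+1})$ on the neck arcs. Now compare $|dx/dr|=|\cot\theta|$ with the same quantity on the sphere of radius $R_i$, where $\cos\theta=r/R_i$. The difference is bounded by a constant times
\[
\begin{cases}
\Xi\,(R_i-r)^{-1/2}&\text{for }r\geqslant1/2,\\
\Xi\,r^{2-m/2}&\text{on the cap, for }r\leqslant1/2,\\
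(a/r)^{m-1}+Jr^{3-m}+D^{1/2}r^{2-m/2}&\text{on the neck arcs, for }2a\leqslant r\leqslant1/2 .
\end{cases}
\]
By~\eqref{J} and $D\leqslant a^{m-1}$, the first bound and the last two terms of the third have integral $o(1)a$. The term $(a/r)^{m-1}$ has integral $O(K^{2-m}a)$ over $r\geqslant Ka$, while for $r\leqslant Ka$ we use the convergence to the catenoid. Letting $K\to\infty$, each neck arc has horizontal length $R_i+(\tau+o(1))a$.

With the weight $r^m$, all three bounds have integral $O(\Xi)$, which gives the formulas for $\varrho$. Next,
\[
\int_{s_0}^\ell(x-x(s_*))\,r^m\,dx=-\frac m2\int_{s_0}^\ell(x-x(s_*))^2r^{m-1}r_s\,ds+O(a^m).
\]
On a sphere the two arcs cancel in this integral, so the same bounds show that it is $o(1)a$. Hence $v_3/v_2=x(s_*)+o(1)a=R_1+R_2+(2\tau+o(1))a$, which is the formula for $G$.

Finally, integrating by parts,
\[
\int_{s_0}^\ell(x-x_0)V\,d\sigma=-\frac1{R_2}\int_{s_0}^\ell H_sr^m\,ds-\int_{s_0}^\ell H_sg_2\,ds .
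\]
By~\eqref{first}, $H_sr^m=(Hr^m-mr^{m-1}\cos\theta)_s$, so the first integral is $O(a^{m-1})$. We also have $|g_2|\leqslant C(a^{m-1}+\eps r^m)$ on $[s_0,s_*]$ and $|g_2|\leqslant C\eps r^m$ on the cap, so the second is $O(a^{m-1}+\eps\Xi)$. Both are $o(1)N$, by~\eqref{J} and~\eqref{u}.
\end{proof}

The unstable mode of the neck is measured by
\[
b=\int Vk\,d\sigma=-\int H_sk_s\,d\sigma,\qquad k=a^{1-m/2}\,\hat h(r/a)\,\chi(2r),
\]
where again $k=0$ on the cap. By~\eqref{pt}, $|b|\leqslant Ca^2N$.

\begin{lem}\label{coer}
If $\eps$ is small enough, every function $w$ on a chain satisfies
\begin{multline*}
cN(w)^2\leqslant\Pi(w)+2\beta a^{-4}\Big(\int wk\,d\sigma\Big)^2\\
+C\Big[\Big(\int_0^{s_0}w\,d\sigma\Big)^2+\Big(\int_{s_0}^\ell w\,d\sigma\Big)^2+\Big(\int_{s_0}^\ell(x-x_0)w\,d\sigma\Big)^2\Big].
\end{multline*}
\end{lem}

\begin{proof}
Otherwise there are chains with $\eps_j\to0$ and functions with $N(w_j)=1$, for which the first two terms on the right have a sum with nonpositive $\limsup$ and the three integrals tend to zero. Along a subsequence, $a^{m/2-1}w_j(s_0+as)$ converges locally uniformly to a function $w^0$ on the catenoid, which vanishes at both ends by~\eqref{pt}. Likewise, $w_j$ converges to $H^1$ functions $w^1$ on the hemisphere and $w^2$ on the sphere.

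By~\eqref{pt}, the parts $Ka\leqslant r\leqslant1/K$ of the neck arcs and $r\leqslant1/K$ of the cap contribute $O(K^{-2})$ to $\int|B|^2w_j^2\,d\sigma$. So this integral converges to the sum of the corresponding integrals of $w^0,w^1,w^2$. Since $\Pi(w_j)=1-2\int|B|^2w_j^2\,d\sigma$, we obtain
\[
0\geqslant\Big[\Pi(w^0)+2\beta\Big(\int hw^0d\sigma\Big)^2\Big]+\Pi(w^1)+\Pi(w^2)+\Big[1-\sum_{i=0}^2N(w^i)^2\Big].
\]
The last bracket is nonnegative by lower semicontinuity. Both $w^2$ and the even extension of $w^1$ are orthogonal to the spherical harmonics of degree zero and one, so $\Pi(w^i)>0$ unless $w^i=0$, for $i=1,2$. By Lemma~\ref{cat}, all three limits vanish. Then the last bracket equals one, a contradiction.
\end{proof}

\begin{prop}\label{energy}
Consider a flow of $(\eps,\delta)$--chains whose initial cap is a piece of a round sphere. Near the pole it is a graph with uniformly bounded $C^3$ norm. If $K\geqslant2$ and $\eps$ is small enough, depending on $K$, then
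\begin{align}
\frac d{dt}(D-Kb^2)&\leqslant-cN^2-(2K-4)\beta a^{-4}b^2+CJ^2,\label{Z}\\
\frac{dG}{dt}&=-\frac mI\,J+o(1)N,\qquad\Big|\frac{dv_1}{dt}\Big|+\Big|\frac{dv_2}{dt}\Big|\leqslant CN .\label{G}
\end{align}
\end{prop}

\begin{proof}
\step1{The pole}
For $r<1/2$ the cap is the graph of a function $U$ on a ball of $\R^m$, bounded in $C^2$. Its equation has the form
\[
U_t+\mathsf a(\nabla U)\nabla^4U=\mathsf b(\nabla U,\nabla^2U)\nabla^3U+\mathsf c(\nabla U,\nabla^2U)
\]
and is uniformly parabolic. Moreover $U_t$ is the divergence of a field bounded in $L^2$ by $C\|H_s\|\leqslant C$. Interpolating with the $C^2$ bound, $\nabla U$ is uniformly H\"older continuous in space and time. We may thus view the equation as a linear one, with H\"older leading coefficients and bounded lower order terms. The interior $W^{4,1}_p$ estimates~\cite{So}, with $p$ large, bound $\nabla^3U$ for $r\leqslant1/4$. They hold up to $t=0$, after subtracting the initial sphere. Since $u=H_s$ on the cap, we get there
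\begin{equation}\label{pole}
|H_s|\leqslant C\ \text{ for }r\leqslant1/4,\qquad\int_{s_*}^\ell|H_s|\,ds\leqslant C\rho+C_\rho D^{1/2}\ \text{ for every }\rho\in(0,1/4).
\end{equation}

\step2{The derivative of $D$}
As $J$ is a minimizer, it can be kept fixed when differentiating $D$. By~\eqref{evol} and~\eqref{evol2},
\[
\frac{dD}{dt}=-2\Pi(V,\widetilde V)+O\Big(\int|B||V|u^2\,d\sigma+J\int_0^{s_*}|B||V||u|\,ds\Big).
\]
We estimate the errors by~\eqref{pt} and~\eqref{u}. On the neck arcs the first is at most $CN^2\int|u|\,ds\leqslant CN^2D^{1/2}a^{1-m/2}\leqslant Ca^{1/2}N^2$. On the cap it is at most $CN^2\int r|H_s|\,ds=o(1)N^2$, by~\eqref{pole}. The second is at most $CJN^2\int_0^{s_*}r^{1-m}ds\leqslant C\delta N^2$. Hence
\begin{equation}\label{Dt}
\frac{dD}{dt}\leqslant-2\Pi(V)+CJN+o(1)N^2 .
\end{equation}

\step3{The derivative of $b$}
We have $da/dt=V(s_0)=O(Na^{1-m/2})$ and $k_s=k'(r)\sin\theta$. By~\eqref{evol2}, \eqref{pt} and the decay of $\hat h$, it follows that $\|\pa_t(k_s)\|+\||B|Vk_s\|\leqslant CNa^{-m/2}$. Using~\eqref{J},
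\[
\frac{db}{dt}=\Pi(V,\Delta k)+O(N/a).
\]
In the variable $(s-s_0)/a$, the functions $a^{m/2-1}k$ and $a^{m/2+1}\Delta k$ converge to $h$ and $\Delta h$ as $\eps\to0$. The convergence holds in $H^1$ with any polynomial weight. Indeed, the only term of $(\Delta k)_s$ not controlled by the $C^2$ convergence of the neck is the one containing $H_s$, and its rescaled $L^2$ norm is at most $Ca^{2-m/2}\|H_s\|\leqslant Ca$. On the catenoid $\Pi(w,\Delta h)=\beta\int hw\,d\sigma$. Scaling back, $db/dt=\beta a^{-4}b+o(1)a^{-2}N$, and so
\[
\frac d{dt}b^2=2\beta a^{-4}b^2+o(1)N^2 .
\]
We combine this with~\eqref{Dt} and with Lemma~\ref{coer} for $w=V$. The three integrals in that lemma are $O(J)+o(1)N$, by~\eqref{u} and Lemma~\ref{gap}. Young's inequality gives~\eqref{Z}.

\step4{The derivative of $G$}
Since $\Psi$ vanishes at the neck and at the pole, the motion of these points gives no contribution, and
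\[
\frac{dv_2}{dt}=\int_{s_0}^\ell\Psi_rV\,ds-a^{m-1}\frac{da}{dt}\int_{s_0}^\ell\chi\,dx=\int_{s_0}^\ell V\,d\sigma+O(a^{m/2}N)=J+o(1)N .
\]
In the same way $dv_1/dt=-J+o(1)N$ and, by Lemma~\ref{gap}, $dv_3/dt=x_0J+o(1)N$. Up to $o(1)$ we have $v_2=2v_1=I/n$ and $v_3/v_2-x_0=1$, while $\varrho'(I/n)=1/I$. Therefore $dG/dt=(-n-1+2)J/I+o(1)N$, which is~\eqref{G}.
\end{proof}

The sign in~\eqref{G} is the key point. The outer ball receives mass at the contact point, and it advances there faster than the central ball recedes.

\section{Global existence and convergence to unequal balls}

\begin{thm}\label{example}
Let $n\geqslant5$ and $\eps>0$. There is an embedded surface diffusion flow $E_t\subseteq\R^n$, defined for all $t\geqslant0$, such that $\pa E_t$ is diffeomorphic to a sphere and $|H-(n-1)|\leqslant\eps$ at all times, with the following property. As $t\to+\infty$, the sets $E_t$ converge in $L^1$ to
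\[
B_{\rho_2}\big(-(\rho_1+\rho_2)e_1\big)\cup B_{\rho_1}(0)\cup B_{\rho_2}\big((\rho_1+\rho_2)e_1\big),\qquad\text{with }0<\rho_1<\rho_2,
\]
and the radius of the two necks is comparable to $t^{-1/(n-4)}$. In particular, the limit is not a critical set of the Area functional under a volume constraint.
\end{thm}

\begin{proof}
We shall fix, in this order, a function $\Gamma$, large constants $K$ and $\Lambda$, and small constants $\eps$, $\delta\ll\eps$ and $a_0\ll\delta^2$. On a chain we set
\[
y=\delta G^{m-2},\qquad Z=D-2b^2,\qquad W=Kb^2-D-y^2 .
\]
By Lemma~\ref{gap}, \eqref{J} and~\eqref{G},
\begin{equation}\label{y}
y\approx J,\qquad|dy/dt|\leqslant C\delta a^{m-3}N=o(1)N .
\end{equation}

\step1{The initial data}
Choose $\Gamma\in C_c^\infty(\R)$ with $\int\Gamma h_s\,ds=-1$. Let $J_0=\delta a_0^{m-2}/c_0$, where $c_0$ is the integral of $r^{1-m}ds$ over the catenoid. For $\xi\in[-1,1]$ solve
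\[
r_s=\sin\theta,\qquad\theta_s=\frac{(m-1)\cos\theta}r-H,\qquad r^{m-1}H_s=-J_0+\xi J_0a_0^{m/2-1}\,\Gamma\Big(\frac{s-s_0}{a_0}\Big),
\]
with $r=a_0$, $\theta=0$ and $H=m$ at $s_0$. As long as $|H-m|\leqslant\eps$ we have $r\approx a_0+|s-s_0|$, and then the last equation gives $|H-m|\leqslant C\delta$. So the solution reaches $r=1/2$ on both sides. Call $h_1$ and $h_2$ the values of $H$ there. Then $h_1-h_2=(1+o(1))\delta$.

By~\eqref{first}, for $1/4\leqslant r\leqslant1/2$ the function $\cos\theta$ differs from $h_ir/m$ by $O(J_0)$, together with its derivatives in $r$. We interpolate between these two functions on this interval, and continue the profile with the spheres of radii $m/h_i$. We stop at the equator of the first sphere, which we place at $x=0$, and reflect.

This gives chains depending continuously on $\xi$ in $C^\infty$, with
\[
[H]=(1+o(1))\delta,\qquad y\approx J_0,\qquad D\leqslant C_\Gamma J_0^2,\qquad b=(\xi+o(1))J_0 .
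\]
For the bound on $D$ we used $J_0$ as a competitor, and for $b$ the identity $\int k_s\,ds=0$. Fix $K\geqslant4$ so large that $W(0)>0$ for $\xi=\pm1$. We require $\Lambda$ to be so large that $Z(0)<\Lambda y(0)^2$ for all $\xi$.

Let $t_\xi\in[0,+\infty]$ be the supremum of the times $t$ such that on $[0,t]$ the flow exists, is a chain, and satisfies $W<0$. We put $t_\xi=0$ if $W(0)\geqslant0$.

\step2{Estimates before the time $t_\xi$}
By~\eqref{u}, $N^2\geqslant cD\geqslant cZ$. So~\eqref{Z}, with $K=2$, and~\eqref{y} give
\[
\frac d{dt}(Z-\Lambda y^2)\leqslant-cZ+Cy^2
\]
if $\eps$ is small, depending on $\Lambda$. For $\Lambda$ large the right hand side is negative when $Z=\Lambda y^2$. Hence $Z<\Lambda y^2$ on $[0,t_\xi)$. Together with $4b^2\leqslant D+y^2$, this yields
\begin{equation}\label{Db}
D+b^2\leqslant Cy^2 .
\end{equation}
From now on the constants may depend on $\Gamma$, $K$ and $\Lambda$. By~\eqref{Z}, \eqref{y} and~\eqref{Db},
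\begin{equation}\label{Zy}
\frac d{dt}\frac Zy\leqslant-c\frac{N^2}y+Cy+o(1)N\leqslant-c'N+C'y .
\end{equation}
Fix $\eta>0$ such that $\eta C'y\leqslant mJ/(2I)$, and then take $\eps$ so small that the error in~\eqref{G} is at most $\eta c'N$. The functions $G_\pm=G\pm\eta Z/y$ equal $(1+o(1))G$ and satisfy
\[
\frac{dG_+}{dt}\leqslant-c\,\delta G_+^{m-2},\qquad\frac{dG_-}{dt}\geqslant-C\delta G_-^{m-2}.
\]
Since $G\approx a$, we conclude that
\begin{equation}\label{rate}
a(t)\approx\big(a_0^{3-m}+\delta t\big)^{-1/(m-3)}\qquad\text{on }[0,t_\xi).
\end{equation}
In particular $\int_0^{t_\xi}y\,dt\leqslant Ca_0$. Integrating~\eqref{Zy}, we get
\begin{equation}\label{length}
\int_0^{t_\xi}N\,dt\leqslant Ca_0 .
\end{equation}

By~\eqref{G} and Lemma~\ref{gap}, the radii $R_1$ and $R_2$ then stay within $Ca_0$ of their initial values. By~\eqref{osc}, $[H]=m/R_1-m/R_2+O(\Xi)$, so $[H]$ stays close to $\delta$. By~\eqref{osc} and~\eqref{pole}, $|H-m|\leqslant\eps/2$. Finally $a\leqslant Ca_0\leqslant\delta^2/2$ and $D\leqslant C\delta^2a^{2m-4}\leqslant a^{m-1}/2$. So all the inequalities defining a chain hold with a margin.

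\step3{Choice of the parameter}
Suppose $t_\xi<+\infty$. By~\eqref{rate}, $a$ is bounded from below on $[0,t_\xi)$. The bound on $\|H_s\|$ and the $C^3$ bound at the pole show that the hypersurfaces are bounded in $C^{2,1/2}$. By Theorem~\ref{ems} and Step~2, the flow continues as a chain slightly beyond $t_\xi$. Hence $W(t_\xi)\geqslant0$.

Whenever $W\geqslant0$ we have $b^2\geqslant y^2/K>0$, and by~\eqref{Z} and~\eqref{y}
\[
\frac{dW}{dt}\geqslant4\beta a^{-4}b^2-Cy^2>0,
\]
because $a$ is small. So $W$ is positive immediately after $t_\xi$, and $b(t_\xi)\neq0$. By continuous dependence on the initial datum, the disjoint sets
\[
\{\xi:\ t_\xi<+\infty,\ b(t_\xi)>0\}\qquad\text{and}\qquad\{\xi:\ t_\xi<+\infty,\ b(t_\xi)<0\}
\]
are open in $[-1,1]$. They contain $1$ and $-1$ respectively, so they do not cover the interval. Thus $t_\xi=+\infty$ for some $\xi$.

\step4{Convergence}
For this $\xi$ the flow is a chain for all time. It is therefore embedded and satisfies $|H-m|\leqslant\eps$. By~\eqref{rate} and~\eqref{J}, $a\approx t^{-1/(n-4)}$ for large $t$, with constants depending on the flow, and $\Xi\to0$. By~\eqref{G} and~\eqref{length}, $v_1$ and $v_2$ converge. By Lemma~\ref{gap}, $R_1$ and $R_2$ then converge to some $\rho_1$ and $\rho_2$, with
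\[
\frac m{\rho_1}-\frac m{\rho_2}=\lim_{t\to+\infty}[H]\geqslant\frac\delta2>0 .
\]
The comparison of the slopes in the proof of Lemma~\ref{gap} shows that the profile converges to the circular arcs of radii $\rho_1$ and $\rho_2$, centered at $x=0$ and at $x=\rho_1+\rho_2$. This completes the proof.
\end{proof}

\begin{rem}
After a dilation, the flows of Theorem~\ref{example} fit into any flat torus $\mathbb T^n$, which is the setting of~\cite{DFM}. Their mean curvature is uniformly as close as we wish to a constant, and their dissipation is as small as we wish, at all times. So, without a closeness assumption like the one in~\cite{DFM}, these two conditions do not imply convergence to a critical set, even for a connected global solution.
\end{rem}

\end{document}
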